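\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linktocpage]{hyperref}
\SetKwInput{KwData}{Input}
\SetKwInput{KwResult}{Output}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Far}{Far}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Id}{Id}

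\title{Subquadratic Eigensolvers for Planar Graphs and Well-Shaped Simplicial Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the entire spectrum of a planar graph, to high precision, in subquadratic time. More generally, let $A$ be an $n\times n$ Hermitian matrix whose nonzero pattern can be split recursively by separators of size $w$. We find all eigenvalues of $A$ within error $\eps\norm{A}$, together with an eigenvector matrix in factored form, in $nw^{\omega-1}\polylog(n/\eps)$ bit operations, where $\omega$ is the exponent of matrix multiplication. The bound is $\Otil(n^{1.686})$ for planar graphs and $\Otil(n^{1.915})$ for the combinatorial Laplacians of well-shaped simplicial complexes in $\R^3$. The earlier bounds were $\Otil(nw^2)$, from rank-structured divide and conquer, and $\Otil(n^\omega)$, from dense diagonalization. Neither is subquadratic on these inputs.

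Our eigensolver needs no assumption on eigenvalue gaps or multiplicities. Its compression step resembles the hollowing in linear system solvers for meshes (Kyng, Peng, Schwieterman, and Zhang [STOC'2018], Ding and Zhang [ESA'2023]) but applies to intervals of the spectrum. We also compute the exact characteristic polynomial of any matrix with such separators, over any field, in $\Otil(nw^{\omega-1})$ field operations.
\end{abstract}

\tableofcontents

\section{Introduction}

Many properties of a graph or a mesh depend on its whole spectrum. The eigenvectors of a graph Laplacian form the Fourier basis of the graph. For a simplicial complex with boundary operators $\partial_i$ and positive diagonal weight matrices $W_i$, the spectrum of the $i$-Laplacian
\begin{equation}\label{eqn:lap}
L_i=\partial_i^\top W_{i-1}\partial_i+\partial_{i+1}W_{i+1}\partial_{i+1}^\top
\end{equation}
refines the $i$th Betti number, which counts only the zero eigenvalues. Such matrices often have small separators. The separator size is $O(n^{1/2})$ for planar graphs \cite{LT79} and $O(n^{2/3})$ for well-shaped meshes in $\R^3$ \cite{MT90,MTTV98}.

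For linear systems, the benefit of separators is well understood. Nested Dissection with fast matrix multiplication takes about $n^{\omega/2}$ operations on planar graphs and $n^{2\omega/3}$ operations on well-shaped meshes \cite{LRT79,MT90,AY10}.\footnote{Throughout, $\omega$ is any constant strictly larger than the exponent of matrix multiplication. One may take $\omega=2.372$ \cite{ADVXXZ25}. The notation $\Otil(\cdot)$ suppresses factors $\polylog(n/\eps)$, where $\eps$ is the error parameter.} Kyng, Peng, Schwieterman, and Zhang \cite{KPSZ18} showed for trusses that it pays to stop the dissection early. Ding and Zhang \cite{DZ23} developed this approach for $1$-Laplacians.

Separators have been less useful for computing the spectrum. A dense Hermitian matrix can be diagonalized in $\Otil(n^\omega)$ time \cite{BGKS23,Sha25,Sob25}. For tridiagonal matrices, the divide-and-conquer method of Cuppen \cite{Cup81}, accelerated by Gu and Eisenstat \cite{GE95}, finds all eigenvalues in nearly-linear time. Vogel, Xia, Cauley, and Balakrishnan \cite{VXCB16} and Ou and Xia \cite{OX22} extended this method to matrices with low-rank off-diagonal blocks. With separators of size $w$, their operation count is $\Otil(nw^2)$. This is quadratic for planar graphs and $\Otil(n^{7/3})$ for meshes in $\R^3$. One can count the eigenvalues below a given shift with one sparse factorization (see \cite{FHT20}), but locating all of them in this way may take $\Omega(n)$ shifts. Spectral density estimators \cite{BKM22} are fast at low accuracy, but their cost grows polynomially in $1/\eps$.

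Exact computation faces the same barrier. The characteristic polynomial of a dense matrix takes $O(n^\omega)$ field operations \cite{NP21}. Wiedemann's method \cite{Wie86} finds the minimal polynomial of a sparse matrix in about $n^2$ operations, and Reif's Nested Dissection over rational functions \cite{Rei01} finds the characteristic polynomial of a symmetric matrix with $\Otil(n(n+w^\omega))$ work. For trees, nearly-linear time is known \cite{Fur14}. To our knowledge, the following question has remained open in both the numerical and the exact setting:
\begin{quote}
Can the \emph{entire spectrum} of a planar graph, or of a well-shaped complex in $\R^3$, be computed in \emph{subquadratic time}?
\end{quote}

We answer it affirmatively, with a construction that resembles the $r$-hollowings of \cite{KPSZ18,DZ23}. Those papers divide a mesh into regions and eliminate the interior of each region. They never factor the resulting dense Schur complement. Instead, they use the thin boundaries of the regions as a substitute for it. In an eigenvalue problem, the Schur complement onto a separator depends on the unknown eigenvalue, and no single substitute is accurate everywhere. We therefore take the regions to be \emph{intervals of the spectrum}. Seen from a distance, such an interval interacts with a separator of size $w$ only through a ``boundary'' of dimension $\Otil(w)$. This lets one dense problem of order $\Otil(w)$ deliver a whole group of eigenvalues.

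\subsection{Our Results}

A \emph{$w$-dissection} of a matrix is a recursive partition of its indices, of logarithmic depth, by separators of size at most $w$ (Definition~\ref{def:dissection}).

\begin{theorem}[Informal statement]\label{thm:informal}
Given an $n\times n$ Hermitian matrix $A$ with a $w$-dissection, we can diagonalize $A$ within error $\eps\norm{A}$ in $\Otil(nw^{\omega-1})$ bit operations. The output lists all $n$ eigenvalues. It also represents the eigenvector matrix in a form that can be applied to a vector, as can its adjoint, in time $\Otil(nw)$.
\end{theorem}

Some implicit representation is necessary, since the eigenvector matrix has $n^2$ entries. For $w=n$ the theorem gives the dense bound. The exponent of $w$ cannot be lowered for all $w$ without counting triangles faster than matrix multiplication, because the eigenvalues of an adjacency matrix $A$ determine $\operatorname{tr}(A^3)$.

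\begin{theorem}[Informal statement]\label{thm:informal_geo}
The time in Theorem~\ref{thm:informal}, including the time to find the dissection, is $\Otil(n^{(\omega+1)/2})=\Otil(n^{1.686})$ for planar graphs. It is $\Otil(n^{(2\omega+1)/3})=\Otil(n^{1.915})$ for every Laplacian $L_i$ of a pure $3$-complex in $\R^3$ whose tetrahedrons have bounded aspect ratio.
\end{theorem}

The graphs may have arbitrary degrees and weights. The complexes may have arbitrary Betti numbers, boundaries, and simplex sizes. A recent preprint \cite{Ope26} bounds the exponent of complex matrix multiplication by $9/4$. With that bound, the two exponents become $13/8$ and $11/6$, up to an arbitrarily small constant. Our improvement relies on fast matrix multiplication: with $\omega=3$ we recover $\Otil(nw^2)$. We do not claim that the exponents in Theorem~\ref{thm:informal_geo} are optimal.

\begin{theorem}[Informal statement]
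The characteristic polynomial of an $n\times n$ matrix with a $w$-dissection, not necessarily symmetric, can be computed deterministically in $\Otil(nw^{\omega-1})$ operations over any field.
\end{theorem}

Several ingredients are borrowed. The outer recursion is that of \cite{Cup81,GE95}. Diagonalizing the two sides of a separator and then coupling them is also the basis of substructuring methods \cite{BL04,BS05}, which aim at the low end of the spectrum. The split into near and far intervals comes from $n$-body algorithms \cite{BH86,GR87}, and Krylov subspaces are a standard tool for compressing transfer functions \cite{Fre03}. The eigensolvers in \cite{GE95,VXCB16,OX22} use far-field expansions to evaluate scalar secular equations, one rank-one update at a time. Our contribution is to use such expansions to shrink the eigenvalue problem itself, for all $w$ separator indices at once, and to prove that the local solutions assemble into one orthonormal eigenbasis.

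\subsection{Motivations and Applications}

The graph Fourier transform is a basic operation in signal processing, and fast versions of it have been sought through numerically fitted sparse factorizations \cite{LGT18}. Theorem~\ref{thm:informal} gives a transform with a worst-case error guarantee and cost $\Otil(n^{3/2})$ on every weighted planar graph.

One diagonalization also gives access to all Lipschitz functions of the matrix (Corollary~\ref{cor:functions}). For example, the cost of computing $e^{\mathrm{i}tA}x$ depends only polylogarithmically on $t$, whereas a polynomial approximation needs degree $\Omega(t\norm{A})$. For simplicial complexes, this applies to heat and wave propagation under the higher-dimensional Laplacians.

\paragraph*{Organization of the Remaining Paper}
Section~\ref{sect:prelim} fixes notation and the cost model, and Section~\ref{sect:main} contains the formal statements. Section~\ref{sect:overview} describes the central step of the eigensolver and reduces its analysis to three lemmas, which are proved in Sections~\ref{sect:hollow} and~\ref{sect:window}. Section~\ref{sect:together} analyzes the recursion, Section~\ref{sect:dissect} constructs dissections, and Section~\ref{sect:charpoly} treats the characteristic polynomial.

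\section{Preliminaries}\label{sect:prelim}

\subsection{Background of Linear Algebra}\label{sect:la}

We write $\norm{\cdot}$ for the Euclidean norm and the operator norm, $M^*$ for the conjugate transpose, $M[S,T]$ for a submatrix, and $\Id$ for the identity. For a scalar $\theta$, we abbreviate $M-\theta\Id$ to $M-\theta$. An \emph{isometry} is a matrix with orthonormal columns.

\paragraph*{Cost Model}
In the numerical algorithms, the real and imaginary parts of all numbers are dyadic rationals with $\polylog(n/\eps)$ bits. Time means bit operations on a random access machine. Matrix products are computed \emph{exactly}, by fast multiplication of integer matrices. If two of the three dimensions of a product are at most $s$ and the third is $m$, then cutting it into square blocks gives time $\Otil((m+s)s^{\omega-1})$.

\paragraph*{Approximate Diagonalization}

\begin{definition}[$\delta$-diagonalization]\label{def:diag}
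Let $M$ be Hermitian. A pair $(Q,\Lambda)$, with $\Lambda$ real and diagonal, is a \emph{$\delta$-diagonalization} of $M$ if some unitary matrix $\Omega$ satisfies
\[
\norm{Q-\Omega}\le\delta \quad\text{and}\quad \norm{M-\Omega\Lambda\Omega^*}\le\delta .
\]
We call $\Omega$ a \emph{witness}. It is used only in the analysis.
\end{definition}

By Weyl's inequality, the sorted diagonal of $\Lambda$ agrees with the sorted eigenvalues of $M$ within $\delta$ in every position.

\begin{fact}\footnote{Fact~\ref{fact:polar} and Lemma~\ref{lem:orth} are routine and are proved in Appendix~\ref{sect:appendix}.}\label{fact:polar}
If $\norm{X^*X-\Id}\le\alpha<1$, then some isometry with the same image as $X$ is within distance $\alpha$ of $X$.
\end{fact}

\begin{theorem}[Dense diagonalization, \cite{Sha25}, building on \cite{BGKS23}]\label{thm:dense}
Let $M$ be an $s\times s$ Hermitian matrix with $\norm{M}\le 9$, and let $0<\delta<1/2$. A randomized algorithm returns, with probability at least $1-\delta$, a $\delta$-diagonalization of $M$ with $O(\log(s/\delta))$-bit entries. It uses $s^\omega\polylog(s/\delta)$ bit operations.
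\end{theorem}

The cited algorithm makes $M-Q\Lambda Q^*$ and $Q^*Q-\Id$ small in norm. Fact~\ref{fact:polar} converts this guarantee into Definition~\ref{def:diag}. Both residuals can be checked by exact multiplication, so repetition gives the stated success probability.

\begin{lemma}[Orthonormalization]\label{lem:orth}
Let $K$ be an $m\times s$ matrix with $\norm{K}\le3$, and let $0<\eta<1/2$. In time $\Otil((m+s)s^{\omega-1})$ we can compute a matrix $\widetilde U$ with at most $s$ columns and $O(\log(ms/\eta))$-bit entries that has the following property with probability at least $1-\eta$. Some isometry $U$ satisfies $\|\widetilde U-U\|\le\eta$ and $\norm{(\Id-UU^*)K}\le\eta$.
\end{lemma}

\paragraph*{Blocked Matrices}
A matrix is \emph{$w$-blocked with $t$ blocks} if it has at most $tw$ rows and columns and is stored as a sum of $t$ matrices, each supported on at most $w$ rows and $w$ columns. Such a matrix, or its adjoint, can be applied to one vector in time $\Otil(tw^2)$ and to $w$ vectors in time $\Otil(tw^\omega)$.

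\subsection{Background of Separators}

The \emph{pattern} of a square matrix $A$ is the graph that joins $i\ne j$ when $A[i,j]$ or $A[j,i]$ is nonzero.

\begin{definition}[$w$-dissection]\label{def:dissection}
Let $A$ be an $n\times n$ matrix and let $1\le w\le n$. A \emph{$w$-dissection} of $A$ is a rooted tree of depth $h=O(\log n)$, with at most two children per node, together with a partition of the indices into possibly empty sets $S_v$, one for each node. Write $R_v$ for the union of the sets $S_u$ in the subtree of $v$. We require that $|S_v|\le w$ for all $v$, and that the pattern has no edge between $R_u$ and $R_{u'}$ when $u$ and $u'$ are siblings.
\end{definition}

We always assume that $|R_v|>w$ when $v$ is not a leaf, since otherwise its subtree can be merged into one leaf. The subtree of $v$ then has at most $2|R_v|/w$ nodes at each positive depth. A missing child is treated as having an empty index set.

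A \emph{pure $d$-complex in $\R^d$} is a linearly embedded simplicial complex in which every simplex is a face of a $d$-simplex. For fixed $d$, we call it \emph{well-shaped} if every $d$-simplex contains a ball whose radius is at least a fixed constant times the diameter of the simplex. Two simplexes are \emph{neighbors} if they share a vertex or are faces of a common simplex. The pattern of the Laplacian in Equation~\eqref{eqn:lap} joins only neighbors.

\section{Main Theorems}\label{sect:main}

We normalize $\norm{A}\le1$. Scaling by a power of two close to the Frobenius norm achieves this and changes $\eps$ by a factor $O(\sqrt n)$.

\begin{theorem}\label{thm:main}
Let $A$ be an $n\times n$ Hermitian matrix with $\norm{A}\le1$ and a given $w$-dissection, and let $0<\eps<1/2$. In time $\Otil(nw^{\omega-1})$, a randomized algorithm computes a pair $(Q,\Lambda)$ that is an $\eps$-diagonalization of $A$ with probability at least $1-\eps$. The matrix $Q$ is returned as a product of $O(\log n)$ matrices, each $w$-blocked with $\Otil(n/w)$ blocks. In particular, $Q$ and $Q^*$ can be applied to a vector in time $\Otil(nw)$.
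\end{theorem}

The proof occupies Sections~\ref{sect:overview} to~\ref{sect:together}. The next theorem is proved in Section~\ref{sect:charpoly}.

\begin{theorem}\label{thm:charpoly}
Let $\F$ be a field, and let $A\in\F^{n\times n}$ have a given $w$-dissection. A deterministic algorithm computes $\det(x\Id-A)$ in $\Otil(nw^{\omega-1})$ field operations.
\end{theorem}

The following theorem is immediate from these two theorems and Lemma~\ref{lem:dissect} below.

\begin{theorem}\label{thm:classes}
The costs in Theorems~\ref{thm:main} and~\ref{thm:charpoly}, including the construction of the dissection, are as follows.
\begin{enumerate}
\item $\Otil(n^{(\omega+1)/2})$, if the pattern of $A$ is planar or excludes a fixed minor.
\item $\Otil(n^{1+(1-1/d)(\omega-1)})$, if $A$ is indexed by simplexes of a given well-shaped pure $d$-complex in $\R^d$ with $n$ simplexes, and its pattern joins only neighbors.
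\item $\Otil(nw^{\omega-1})$, if the pattern has a given tree decomposition of width $w\ge 1$ with $O(n)$ bags.
\end{enumerate}
\end{theorem}

\section{Algorithm Overview}\label{sect:overview}

We process the dissection from the leaves to the root. Suppose that the two sides of a separator have been diagonalized. In their eigenbases, the matrix takes the \emph{arrowhead} form
\begin{equation}\label{eqn:arrow}
M=\begin{pmatrix}D&W\\ W^*&B\end{pmatrix},
\end{equation}
where $D$ is real and diagonal and $B$ has order at most $w$. We call the diagonal entries of $D$ the \emph{poles}, and the coordinates of $B$ the \emph{tip}. The main task is to diagonalize $M$.

\begin{lemma}[Arrowhead eigensolver]\label{lem:arrow}
Let $M$ be an $N\times N$ Hermitian matrix of the form \eqref{eqn:arrow} with $\norm{M}\le2$ and $1\le w\le N$, and let $0<\delta<1/2$. In time $\Otil(Nw^{\omega-1})$ we can compute a pair $(Q,\Lambda)$ that is a $\delta$-diagonalization of $M$ with probability at least $1-\delta$. The matrix $Q$ is a product of two $w$-blocked matrices with $\Otil(N/w)$ blocks. The entries of these two factors and of $\Lambda$ have $O(\log(N/\delta))$ bits. Here $\Otil$ hides powers of $\log(N/\delta)$ and of the bit length of the input entries.
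\end{lemma}

\subsection{Eigensolver for Arrowhead Matrices}

A number $\lambda$ that is not a pole is an eigenvalue of $M$ exactly when the Schur complement
\[
B-\lambda-W^*(D-\lambda)^{-1}W
\]
is singular. Factoring this matrix separately for each eigenvalue would cost about $Nw^\omega$. We instead divide the real line into $\Otil(N/w)$ \emph{windows}. For each window, we retain the nearby poles and replace each distant region of poles by a small subspace. The reduced matrix is still Hermitian and has order $\Otil(w)$, so Theorem~\ref{thm:dense} applies to it.

\subsubsection{Perturbing the Matrix}\label{sect:perturb}

Let $\gamma$, $g$, and $\eta$ be the largest powers of two such that
\begin{equation}\label{eqn:params}
\gamma\le\frac{\delta}{20N},\qquad g\le\frac{\delta\gamma}{4N},\qquad \eta\le\frac{\delta\gamma g}{3200LN},\qquad\text{where } L=\log_2\frac{8}{\gamma}.
\end{equation}
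Let $p=\lceil\log_3(2/\eta)\rceil$. Both $L$ and $p$ are $O(\log(N/\delta))$.

We sort the poles and add $3i\gamma$ to the $i$th smallest. We then add $\tau\Id$ to $M$, where $\tau$ is uniform in $\{0,g,2g,\dots,\gamma-g\}$. These changes have total norm at most $4N\gamma\le\delta/5$. From now on, $M$ denotes the perturbed matrix. It satisfies $\norm{M}\le3$ and $\norm{W}\le2$, and any two poles are at least $3\gamma$ apart.

For each eigenvalue, at most two of the $\gamma/g$ choices of $\tau$ put it at distance less than $g$ from $\gamma\Z$. So with probability at least $1-2Ng/\gamma\ge1-\delta/2$,
\begin{equation}\label{eqn:gap}
\dist(\lambda,\gamma\Z)\ge g\quad\text{for every eigenvalue $\lambda$ of $M$.}
\end{equation}
This keeps the eigenvalues away from the endpoints of the windows. They may still be arbitrarily close to each other.

\subsubsection{Partitioning the Spectrum}

All intervals below are half-open. For an interval $I$, let $|I|$ be its length, and let $3I$ be the union of $I$ and its two adjacent translates.

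\begin{definition}[Spectral hollowing]
Start with $[-4,4)$, and repeatedly halve any interval $I$ for which $3I$ contains more than $w$ poles. The leaves of the resulting tree are the \emph{windows}. If an interval $I$ of the tree has parent $I'$, then $3I'\setminus3I$ is a union of three translates of $I$, which we call the \emph{regions} of $I$. For a window $I$, let $\Far(I)$ be the set of all regions of $I$ and of its ancestors.
\end{definition}

\begin{lemma}[Size of the hollowing]\label{lem:hollow}
There are at most $7LN/w$ windows and at most $21LN/w$ regions. Every pole lies in at most $L$ regions. The endpoints of the windows lie in $\gamma\Z$, and every region has length at least $\gamma$. Moreover, for every window $I$:
\begin{enumerate}
\item $3I$ contains at most $w$ poles, and every other pole lies in exactly one region of $\Far(I)$;
\item $\Far(I)$ has at most $3L$ members;
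\item $|J|\le\dist(\theta,J)\le3|J|$ for all $\theta\in I$ and $J\in\Far(I)$.
\end{enumerate}
\end{lemma}

For a region $J$, let $D_J$ be the diagonal matrix of its poles, and let $W_J$ consist of the corresponding rows of $W$. If $c_J$ is the midpoint of $J$, define
\[
X_J=\frac{D_J-c_J}{|J|},\qquad K_J=\begin{pmatrix}W_J& X_JW_J&\cdots&X_J^{p-1}W_J\end{pmatrix}.
\]
Since $\norm{X_J}\le1/2$, we have $\norm{K_J}^2\le4\sum_{k\ge0}4^{-k}\le9$. Let $\widetilde U_J$ and $U_J$ be the matrices that Lemma~\ref{lem:orth} provides for $K_J$ and $\eta$. We call the image of $U_J$ the \emph{boundary} of $J$. It has dimension at most $pw$, however many poles $J$ contains. The next lemma shows that a distant window barely sees the rest of the region.

\begin{lemma}[Boundary of a region]\label{lem:boundary}
If $\theta$ is real and $\dist(\theta,J)\ge|J|$, then
\[
\norm{(\Id-U_JU_J^*)(\theta-D_J)^{-1}W_J}\le\frac{2\eta}{|J|}.
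\]
\end{lemma}

For a window $I$, let $V_I$ be the block-diagonal isometry that is the identity on the tip and on the poles in $3I$, and that equals $U_J$ on each $J\in\Far(I)$. It has $O(Lpw)$ columns. Define $\widetilde V_I$ in the same way from the matrices $\widetilde U_J$.

\begin{lemma}[Eigenpairs of a window]\label{lem:window}
Let $I$ be a window. Let $\Omega_I$ be unitary and $\Theta_I$ be real and diagonal, with $\norm{V_I^*MV_I-\Omega_I\Theta_I\Omega_I^*}\le10\eta$. For each diagonal entry $\theta$ of $\Theta_I$ that lies in $I$, with corresponding column $y$ of $\Omega_I$, call $(\theta,V_Iy)$ a \emph{kept pair}. Put $\rho=100L\eta/\gamma$.
\begin{enumerate}
\item Every kept pair $(\theta,x)$ satisfies $\norm{Mx-\theta x}\le\rho$.
\item If \eqref{eqn:gap} holds, then every unit eigenvector of $M$ with eigenvalue in $I$ is within distance $\rho/g$ of the span of the kept vectors.
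\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:hollow} and~\ref{lem:boundary} are proved in Section~\ref{sect:hollow}, and Lemma~\ref{lem:window} in Section~\ref{sect:window}.

\subsubsection{Proof of Lemma~\ref{lem:arrow}}

\begin{algorithm}[ht]
\caption{\textsc{ArrowheadSolver}$(M,w,\delta)$}\label{alg:arrow}
\KwData{A matrix $M$ as in Lemma~\ref{lem:arrow} and an error parameter $\delta$}
\KwResult{A $\delta$-diagonalization $(Q,\Lambda)$ of $M$}
Perturb $M$ as in Section~\ref{sect:perturb} and build its spectral hollowing.

\For{each region $J$ that contains a pole}{
Compute $\widetilde U_J$, $\widetilde U_J^*D_J\widetilde U_J$, and $\widetilde U_J^*W_J$.
}
\For{each window $I$}{
Assemble $\widetilde V_I^*M\widetilde V_I$ from the stored matrices.

Compute an $\eta$-diagonalization $(Y_I,\Theta_I)$ of it by Theorem~\ref{thm:dense}.

For each diagonal entry $\theta\in I$ of $\Theta_I$, with column $\tilde y$ of $Y_I$, append $\theta$ to $\Lambda$ and, implicitly, the column $\widetilde V_I\tilde y$ to $Q$.
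}
\Return{$(Q,\Lambda)$}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:arrow}]
We run Algorithm~\ref{alg:arrow}. It makes at most $28LN$ calls to Lemma~\ref{lem:orth} and Theorem~\ref{thm:dense}, each of which fails with probability at most $\eta$. So with probability at least $1-\delta$, all calls succeed and \eqref{eqn:gap} holds. We assume this from now on.

We have $\|\widetilde V_I-V_I\|\le\eta$, and hence $\|\widetilde V_I^*M\widetilde V_I-V_I^*MV_I\|\le3(2\eta+\eta^2)\le9\eta$. Thus a witness $\Omega_I$ for $(Y_I,\Theta_I)$ meets the hypothesis of Lemma~\ref{lem:window}. Each column of $Q$ is within distance $\eta(1+\eta)+\eta\le3\eta$ of the corresponding kept vector. Set
\[
\kappa=\frac{2\rho}{g}=\frac{200L\eta}{\gamma g}\le\frac{\delta}{16N}.
\]

\emph{The kept vectors are nearly orthonormal.}
Those from a single window are exactly orthonormal. By the first part of Lemma~\ref{lem:window}, every kept value is within $\rho\le g/2$ of an eigenvalue of $M$. By \eqref{eqn:gap}, it is therefore at distance at least $g/2$ from $\gamma\Z$. If $(\theta,x)$ and $(\theta',x')$ come from different windows, then an endpoint lies between $\theta$ and $\theta'$, so $|\theta-\theta'|\ge g$. Since
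\[
(\theta-\theta')\,x^*x'=x^*(M-\theta')x'-\big((M-\theta)x\big)^*x',
\]
we obtain $|x^*x'|\le2\rho/g=\kappa$.

\emph{There are exactly $N$ kept vectors.}
Any $N+1$ of them would have a strictly diagonally dominant Gram matrix, which is impossible in $\C^N$. Suppose there were fewer than $N$, and let $u$ be a unit vector orthogonal to all of them. Take an orthonormal eigenbasis $x_1,\dots,x_N$ of $M$. Every eigenvalue lies in a window, so the second part of Lemma~\ref{lem:window} gives $|u^*x_j|\le\kappa$ for all $j$. Then $1=\sum_j|u^*x_j|^2\le N\kappa^2<1$, a contradiction.

\emph{Error.}
Let $X$ be the square matrix of kept vectors. Then $\norm{X^*X-\Id}\le N\kappa$, and Fact~\ref{fact:polar} gives a unitary $\Omega$ with $\norm{X-\Omega}\le N\kappa$. Consequently,
\begin{align*}
\norm{Q-\Omega}&\le3\eta\sqrt N+N\kappa\le2N\kappa\le\delta,\\
\norm{M\Omega-\Omega\Lambda}&\le\norm{MX-X\Lambda}+(\norm{M}+\norm{\Lambda})N\kappa\le\sqrt N\rho+7N\kappa\le8N\kappa\le\delta/2.
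\end{align*}
Undoing the perturbation adds at most $\delta/5$ to the second bound. So $(Q,\Lambda)$ is a $\delta$-diagonalization of the input.

\emph{Representation.}
Let $G$ consist of the $N\times N$ identity followed by all the matrices $\widetilde U_J$, each padded with zero rows outside $J$. Every $\widetilde V_I$ is a selection of columns of $G$. Hence $Q=GY$, where $Y$ holds the retained columns of each $Y_I$ in the rows given by that selection. Let $m_J$ be the number of poles in $J$. By Lemma~\ref{lem:hollow}, $\sum_Jm_J\le LN$. So $G$ needs $\lceil N/w\rceil+\sum_Jp\lceil m_J/w\rceil=\Otil(N/w)$ blocks. The matrix $Y$ needs $O(L^2p^2)$ blocks per window, and $\Otil(N/w)$ blocks in total.

\emph{Time.}
Once the poles are sorted, the hollowing can be built by binary search in time $\Otil(N)$. Region $J$ takes time $\Otil((m_J+pw)(pw)^{\omega-1})$, and each window takes time $\Otil((Lpw)^\omega)$. By Lemma~\ref{lem:hollow}, the total is $\Otil(Nw^{\omega-1})$.
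\end{proof}

\subsection{Finding Dissections}

The separators needed for Theorem~\ref{thm:classes} come from known techniques. We give the details in Section~\ref{sect:dissect}.

\begin{lemma}[Finding a dissection]\label{lem:dissect}
In the three cases of Theorem~\ref{thm:classes} we can compute, respectively, an $O(\sqrt n)$-dissection in time $\Otil(n^{3/2})$, an $O(n^{1-1/d})$-dissection in time $\Otil(n)$, and an $O(w)$-dissection in time $\Otil(nw)$.
\end{lemma}

\section{Hollowing the Spectrum}\label{sect:hollow}

We first count the windows and regions. We then show that the boundary of a region captures its influence on distant windows.

\begin{proof}[Proof of Lemma~\ref{lem:hollow}]
If $|I|=\gamma$, then $3I$ contains at most one pole, so $I$ is not halved. Thus the tree has at most $L$ levels below the root, all endpoints lie in $\gamma\Z$, and all regions have length at least $\gamma$.

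A pole lies in $3I$ for at most three intervals $I$ of a given level. So at most $3N/w$ intervals are halved on each level, and the tree has at most $1+6LN/w\le7LN/w$ nodes. Each node contributes at most three regions. Distinct regions of equal length are disjoint, so a pole lies in at most $L$ regions.

Let $[-4,4)=I_0\supset I_1\supset\dots\supset I_k=I$ be the path to a window. All poles lie in $3I_0$, which is the disjoint union of $3I$ and the sets $3I_{j-1}\setminus3I_j$ for $1\le j\le k$. Together with the stopping rule, this proves the first two items.

For the third, let $J$ be a region of $I_j$. Up to scaling, translation, and reflection, $I_j$ has endpoints $0,1$ and $I_{j-1}$ has endpoints $0,2$. Then $J$ is one of the unit intervals with left endpoint $-2$, $2$, or $3$. Every point of $I_j$ is at distance between $1$ and $3$ from each of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boundary}]
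Let $\xi=(\theta-c_J)/|J|$, so that $|\xi|\ge3/2$. For a unit vector $z$,
\[
|J|\,(\theta-D_J)^{-1}W_Jz=(\xi-X_J)^{-1}W_Jz=\sum_{k\ge0}\xi^{-k-1}X_J^kW_Jz.
\]
The terms with $k\ge p$ have total norm at most $2\sum_{k\ge p}\frac23\,3^{-k}=2\cdot3^{-p}\le\eta$. The terms with $k<p$ sum to $K_Ja$, where $a$ is the concatenation of the vectors $\xi^{-k-1}z$. We have $\norm{a}^2\le\sum_{k\ge1}(4/9)^k<1$. Therefore $\norm{(\Id-U_JU_J^*)K_Ja}\le\eta$ by the choice of $U_J$. Adding the two bounds proves the lemma.
\end{proof}

\section{Eigensolver for a Window}\label{sect:window}

This section proves Lemma~\ref{lem:window}. Fix the window $I$, and write $V=V_I$ and $M_I=V^*MV$. For $x\in\C^N$, let $x_J$ be its restriction to the poles in a region $J$.

\subsection{Residuals of the Kept Pairs}

Compressing a Hermitian matrix to a subspace can create spurious eigenvalues in the middle of its spectrum. This does not happen inside $I$, because each region is compressed separately and $D_J-\theta$ is definite for $\theta\in I$. The proof is the usual quasi-optimality argument for Galerkin approximations.

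\begin{proof}[Proof of Lemma~\ref{lem:window}, first part]
Let $(\theta,x)$ be a kept pair with $x=Vy$, and let $r=(M-\theta)x$. Then
\[
\norm{V^*r}=\norm{(M_I-\theta)y}\le10\eta.
\]
On the tip and on the poles in $3I$, the vectors $r$ and $V^*r$ coincide. It remains to bound $r_J$ for $J\in\Far(I)$.

Let $z$ be the tip part of $x$, so that $\norm{z}\le1$. Define
\[
E=D_J-\theta,\qquad P=U_JU_J^*,\qquad u=(\theta-D_J)^{-1}W_Jz,\qquad e=u-Pu,\qquad f=x_J-Pu.
\]
Then $r_J=Ex_J+W_Jz=E(f-e)$. The vector $f$ lies in the image of $P$, and $\norm{e}\le2\eta/|J|$ by Lemma~\ref{lem:boundary}.

Let $\Delta=\dist(\theta,J)$. By Lemma~\ref{lem:hollow}, $|J|\le\Delta\le3|J|$. The eigenvalues of $E$ all have the same sign, and their absolute values lie in $[\Delta,2\Delta]$. Hence
\[
\Delta\norm{f}^2\le|f^*Ef|=|f^*r_J+f^*Ee|\le\norm{f}\big(\norm{U_J^*r_J}+2\Delta\norm{e}\big).
\]
It follows that
\[
\norm{r_J}\le2\Delta(\norm{f}+\norm{e})\le2\norm{U_J^*r_J}+6\Delta\norm{e}\le2\norm{U_J^*r_J}+36\eta.
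\]
The vectors $U_J^*r_J$ are the remaining blocks of $V^*r$, and there are at most $3L$ of them. By the triangle inequality,
\[
\norm{r}\le2\norm{V^*r}+36\eta\sqrt{3L}\le83L\eta\le\rho.\qedhere
\]
\end{proof}

\subsection{Completeness of the Kept Pairs}

\begin{proof}[Proof of Lemma~\ref{lem:window}, second part]
Let $Mx=\lambda x$ with $\norm{x}=1$ and $\lambda\in I$, and let $z$ be the tip part of $x$. For $J\in\Far(I)$, the rows of this equation indexed by $J$ give $x_J=(\lambda-D_J)^{-1}W_Jz$. By Lemmas~\ref{lem:hollow} and~\ref{lem:boundary},
\[
\norm{x-VV^*x}\le\sqrt{3L}\cdot\frac{2\eta}{\gamma}\le\beta,\qquad\text{where }\beta=\frac{4L\eta}{\gamma}.
\]
Put $y=V^*x$. Since $(M-\lambda)x=0$ and $\norm{M-\lambda}\le6$,
\[
\norm{(M_I-\lambda)y}=\norm{V^*(M-\lambda)(VV^*x-x)}\le6\beta.
\]
Thus $\norm{(\Theta_I-\lambda)\Omega_I^*y}\le6\beta+10\eta$.

By \eqref{eqn:gap}, every diagonal entry of $\Theta_I$ outside $I$ is at distance at least $g$ from $\lambda$. So the component of $y$ along the columns of $\Omega_I$ that are not kept has norm at most $(6\beta+10\eta)/g$. The distance from $x$ to the span of the kept vectors is therefore at most
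\[
\beta+\frac{6\beta+10\eta}{g}\le\frac{7\beta+10\eta}{g}\le\frac{\rho}{g}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:together}

We now apply the arrowhead eigensolver at every internal node of the dissection.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\eps/2^{h+1}$. Since $h=O(\log n)$, we have $\log(1/\delta)=O(\log(n/\eps))$. For each node $v$ we compute an approximate diagonalization $(Q_v,\Lambda_v)$ of $A_v=A[R_v,R_v]$.

At a leaf, we use Theorem~\ref{thm:dense} with error $\delta$. At any other node, let $(Q_1,\Lambda_1)$ and $(Q_2,\Lambda_2)$ be the results for the children, and let $R_1$ and $R_2$ be their index sets. We form the matrix $M$ of Equation~\eqref{eqn:arrow} with
\[
D=\diag(\Lambda_1,\Lambda_2),\qquad W=\diag(Q_1,Q_2)^*A[R_1\cup R_2,S_v],\qquad B=A[S_v,S_v].
\]
Lemma~\ref{lem:arrow} gives a $\delta$-diagonalization $(\widehat Q_v,\Lambda_v)$ of $M$. We set $Q_v=\diag(Q_1,Q_2,\Id)\,\widehat Q_v$ and keep this product unevaluated. There are fewer than $2^{h+1}$ nodes, so all calls succeed with probability at least $1-\eps$.

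\emph{Error.}
We show by induction that a node of height $j$ receives an $e_j$-diagonalization, where $e_j=(2^{j+1}-1)\delta\le\eps$. This holds at the leaves. For $j\ge1$, let $\Omega_1$ and $\Omega_2$ be witnesses for the children, and put $\Omega'=\diag(\Omega_1,\Omega_2,\Id)$. Recall that $A[R_1,R_2]=0$. The difference $\Omega'^*A_v\Omega'-M$ is thus the sum of two matrices of norm at most $e_{j-1}$: a block-diagonal one, from the errors in $\Lambda_1$ and $\Lambda_2$, and an off-diagonal one, from the error in $W$. In particular, $\norm{M}\le1+2e_{j-1}\le2$, as Lemma~\ref{lem:arrow} requires.

Let $\widehat\Omega$ be a witness for $M$, and put $\Omega=\Omega'\widehat\Omega$. Then
\[
\norm{A_v-\Omega\Lambda_v\Omega^*}\le2e_{j-1}+\delta=e_j,\qquad
\norm{Q_v-\Omega}\le e_{j-1}(1+\delta)+\delta\le e_j.
\]

\emph{Representation.}
Unrolling the recursion writes $Q_v$ as a product with two factors for each depth of the subtree of $v$. Each factor is a direct sum of an identity matrix and one matrix for each node $u$ at that depth. The matrix for $u$ has $\Otil(1+|R_u|/w)$ blocks. At a fixed depth the sets $R_u$ are disjoint, and there are $O(1+|R_v|/w)$ of them. So every factor has $\Otil(1+|R_v|/w)$ blocks. The entries of the factors have $O(\log(n/\eps))$ bits, and there are $O(\log n)$ factors. They can therefore be applied one after another exactly, using numbers with $\polylog(n/\eps)$ bits.

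\emph{Time.}
At an internal node, $W$ is obtained by applying $Q_1^*$ and $Q_2^*$ to at most $w$ vectors. Since $|R_v|>w$, this takes time $\Otil(|R_v|w^{\omega-1})$, as does the call to Lemma~\ref{lem:arrow}. The sizes $|R_v|$ sum to at most $n$ at each depth. There are $\Otil(n/w)$ leaves, and each takes time $\Otil(w^\omega)$. The total is $\Otil(nw^{\omega-1})$.
\end{proof}

\begin{corollary}[Matrix functions and singular values]\label{cor:functions}
The following hold with probability at least $1-\eps$.
\begin{enumerate}
\item Let $A$ be as in Theorem~\ref{thm:main}, and let $\ell\ge1$. After preprocessing in time $\Otil(nw^{\omega-1})$, we can compute $f(A)x$ within error $\eps\norm{x}$ in time $\Otil(nw)$, for any vector $x$ and any $\ell$-Lipschitz function $f:\R\to\C$ with $|f|\le1$. Here $\Otil$ also hides powers of $\log\ell$, and we assume that $f$ can be evaluated within $\eps/4$ in time $\Otil(1)$.
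\item Let $A$ be any square matrix with $\norm{A}\le1$ and a given $w$-dissection. We can compute all its singular values within $\eps$ in time $\Otil(nw^{\omega-1})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first part, compute an $\eps'$-diagonalization with $\eps'=\eps/(8\ell\sqrt n)$. Let $\Omega$ be a witness, and put $A'=\Omega\Lambda\Omega^*$. If $Au=\lambda u$ and $A'u'=\lambda'u'$, then $u^*(f(A)-f(A'))u'=(f(\lambda)-f(\lambda'))u^*u'$ and $u^*(A-A')u'=(\lambda-\lambda')u^*u'$. Summing over two orthonormal eigenbases gives
\[
\norm{f(A)-f(A')}_F\le\ell\norm{A-A'}_F\le\eps/8.
\]
Also, $\norm{f(A')-Qf(\Lambda)Q^*}\le3\eps'\le3\eps/8$. Rounding $f(\Lambda)$ adds at most $(1+\eps')^2\eps/4\le\eps/2$. So we can return $Qf(\Lambda)Q^*x$ with $f(\Lambda)$ rounded.

For the second part, apply Theorem~\ref{thm:main} to $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, whose eigenvalues are the singular values of $A$ and their negatives. Placing both copies of each index at the same node gives a $2w$-dissection.
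\end{proof}

\section{Computing a Dissection}\label{sect:dissect}

For complexes we use a separator theorem for fat objects, in the spirit of Smith and Wormald \cite{SW98}. The argument below follows Har-Peled \cite{Har11} and finds its starting cube as in \cite{HM05}. We include it to make clear that nothing is assumed about the boundary of the complex or the sizes of its simplexes.

\begin{lemma}[Separator for a $d$-complex]\label{lem:sep}
Let $\calK$ be a well-shaped pure $d$-complex in $\R^d$, and let $\Sigma$ be a set of $m\ge4\cdot5^d$ of its simplexes. We can remove $O(m^{1-1/d})$ members of $\Sigma$ and split the rest into two sets of size $(1-\Omega(1))m$, so that no two neighbors lie in different sets. The number of operations is linear in the number of pairs $(\sigma,T)$ with $\sigma\in\Sigma$ and $T$ a $d$-simplex containing $\sigma$.
\end{lemma}

\begin{proof}
Represent each $\sigma\in\Sigma$ by its barycenter; these points are distinct. Let $k=\lfloor m/(2\cdot5^d)\rfloor\ge2$, and let $\ell^*>0$ be the smallest side length of a closed axis-parallel cube containing $k$ of the points. In each coordinate, the projection of this cube contains an order statistic whose rank is a multiple of $k$. These order statistics define a grid of $O(1)$ points, one of which lies in the cube. Trying each grid point as a center, we find by selection a cube $\Gamma$ of side $\ell\le2\ell^*$ that contains at least $k$ points. The concentric cube of side $2\ell$ is covered by $5^d$ cubes of side less than $\ell^*$, so it contains at most $m/2$ points.

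Let $t=\lceil m^{1/d}\rceil$, and consider the concentric cubes of side $\ell(1+j/t)$ for $1\le j\le t$. The open $\ell/(4t)$-neighborhoods of their surfaces, in the maximum norm, are disjoint. Choose a surface $H$ whose neighborhood contains at most $m/t$ of the points. We remove every $\sigma\in\Sigma$ that lies in a $d$-simplex meeting $H$.

The $d$-simplexes of diameter less than $\ell/(4t)$ cause at most $m/t$ removals, by the choice of $H$. Consider any other $d$-simplex that meets $H$, and shrink it toward a point of the intersection until its diameter is $\ell/(4t)$. The shrunken simplexes have disjoint interiors and volume $\Omega((\ell/t)^d)$ each. They lie in a neighborhood of $H$ of volume $O(\ell^d/t)$, so there are $O(t^{d-1})$ of them. Each has $O(1)$ faces. In total we remove $O(m^{1-1/d})$ simplexes.

For a remaining $\sigma$, the union of the $d$-simplexes containing $\sigma$ is connected and misses $H$. It therefore lies inside $H$ or outside $H$. The unions for two neighbors intersect, so neighbors lie on the same side. At most $m/2$ simplexes are inside, and at most $m-k$ are outside.
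\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dissect}]
In each case we split recursively, and the depth is $O(\log n)$. An $m$-vertex planar graph has an $O(\sqrt m)$-vertex separator whose two sides have at most $2m/3$ vertices each, and it can be found in linear time \cite{LT79}. The same holds for graphs that exclude a fixed minor, in time $O(m^{3/2})$ \cite{AST90}. For a complex we use Lemma~\ref{lem:sep}, which takes $O(n)$ operations at each depth. For a tree decomposition, we first reduce the degree of the tree to three by duplicating bags. We then repeatedly cut a balanced edge of the tree. The separator consists of the not yet assigned vertices common to the two bags of that edge.
\end{proof}

\section{Computing the Characteristic Polynomial}\label{sect:charpoly}

In this section we prove Theorem~\ref{thm:charpoly}. As in \cite{Rei01}, we eliminate the sets $R_v$ from $x\Id-A$ over the field $\F(x)$. Written entry by entry, the resulting Schur complement has about $w^2$ entries of degree up to $|R_v|$. We store it instead as a quotient of two polynomial matrices with $\Otil(w(w+|R_v|))$ coefficients in total.

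We need the following results on polynomial matrices. For a vector $s$ of nonnegative integers, the \emph{$s$-degree} of a polynomial vector $z$ is $\max_j(s_j+\deg z_j)$.

\begin{theorem}[Kernel bases \cite{ZLS12} and determinants \cite{LNZ17}]\label{thm:poly}
Let $F$ and $H$ be matrices over $\F[x]$ with at most $k$ rows and the same number, at most $k$, of columns. Suppose that the $j$th column of each has degree at most $s_j\ge0$, and let $\xi=\sum_js_j$. Each of the following can be computed deterministically in $\Otil(k^{\omega-1}(k+\xi))$ field operations:
\begin{enumerate}
\item a polynomial matrix $Z$ whose columns form a basis of the right kernel of $F$ and have $s$-degrees summing to at most $\xi$;
\item the product $HZ$;
\item $\det F$, if $F$ is square and nonsingular.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:charpoly}]
For a node $v$, let $C_v$ be the union of the sets $S_u$ over its proper ancestors, so that $|C_v|\le wh$. Define
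\[
\chi_v=\det(x-A[R_v,R_v]),\qquad T_v=A[C_v,R_v]\,(x-A[R_v,R_v])^{-1}A[R_v,C_v].
\]
Going up the tree, we compute $\chi_v$ and square polynomial matrices $P_v$ and $N_v$ such that
\begin{equation}\label{eqn:inv}
T_v=P_vN_v^{-1},\quad\text{and the column degrees of }\begin{pmatrix}N_v\\P_v\end{pmatrix}\text{ sum to at most }|R_v|.
\end{equation}
For a missing child we take $\chi=1$, $P=0$, and $N=\Id$. At the root, $\chi_v$ is the answer.

Fix $v$, and use subscripts $1$ and $2$ for its children. Put $S=S_v$, $C=C_v$, and $K=S\cup C$, and note that $K=C_1=C_2$. For $u_1,u_2,z\in\F(x)^K$, let $q=P_1u_1+P_2u_2$. Define polynomial matrices $F$ and $H$ by
\[
F\begin{pmatrix}u_1\\u_2\\z\end{pmatrix}=\begin{pmatrix}N_1u_1-z\\N_2u_2-z\\xz_S-A[S,K]z-q_S\end{pmatrix},\qquad
H\begin{pmatrix}u_1\\u_2\\z\end{pmatrix}=\begin{pmatrix}z_C\\A[C,S]z_S+q_C\end{pmatrix}.
\]

\emph{Computing $\chi_v$.}
Let $F_0$ be the square matrix obtained from $F$ by deleting the columns of $z_C$. Eliminating $u_1$ and $u_2$ from $F_0$ leaves $x-A[S,S]-T_1[S,S]-T_2[S,S]$. This is the Schur complement of $x-A[R_v,R_v]$ onto $S$. Therefore
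\[
\chi_v=\chi_1\chi_2\,\frac{\det F_0}{\det N_1\det N_2}.
\]
In particular, $F_0$ is nonsingular. So the map $(u_1,u_2,z)\mapsto z_C$ is an isomorphism from the kernel of $F$ onto $\F(x)^C$.

\emph{Computing $P_v$ and $N_v$.}
Given a vector in the kernel of $F$, define $y\in\F(x)^{R_v}$ by $y_S=z_S$ and $y_{R_i}=(x-A[R_i,R_i])^{-1}A[R_i,K]z$. The first two blocks of $F$ give $P_iu_i=T_iz=A[K,R_i]y_{R_i}$. The third block, together with the definition of $y_{R_i}$, then says that
\[
(x-A[R_v,R_v])\,y=A[R_v,C]\,z_C.
\]
Hence $H$ maps this kernel vector to $(z_C,A[C,R_v]y)=(z_C,T_vz_C)$. It follows that for any kernel basis $Z$ of $F$,
\[
HZ=\begin{pmatrix}N_v\\P_v\end{pmatrix}\quad\text{with $N_v$ nonsingular and } P_v=T_vN_v.
\]

Let $s$ list the column degrees of $\left(\begin{smallmatrix}F\\H\end{smallmatrix}\right)$. By \eqref{eqn:inv}, the columns of $u_i$ contribute at most $|R_i|$ to $\sum_js_j$. The columns of $z_S$ have degree one, and those of $z_C$ have degree zero. So $\sum_js_j\le|R_v|$. We take $Z$ from Theorem~\ref{thm:poly}. The degree of a column of $HZ$ is at most the $s$-degree of the corresponding column of $Z$. Thus \eqref{eqn:inv} holds at $v$.

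\emph{Cost.}
All matrices have $O(w(h+1))$ rows and columns. By Theorem~\ref{thm:poly} and fast polynomial arithmetic, node $v$ takes $\Otil(w^{\omega-1}(w+|R_v|))$ field operations. There are $\Otil(n/w)$ nodes, and $\sum_v|R_v|\le n(h+1)$. The total is $\Otil(nw^{\omega-1})$.
\end{proof}

\begin{thebibliography}{ADVXXZ25}\small

\bibitem[ADVXXZ25]{ADVXXZ25} J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, and R. Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.

\bibitem[AST90]{AST90} N. Alon, P. Seymour, and R. Thomas. A separator theorem for graphs with an excluded minor and its applications. In \emph{STOC}, 1990.

\bibitem[AY10]{AY10} N. Alon and R. Yuster. Solving linear systems through nested dissection. In \emph{FOCS}, 2010.

\bibitem[BGKS23]{BGKS23} J. Banks, J. Garza-Vargas, A. Kulkarni, and N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found. Comput. Math.}, 23, 2023.

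\bibitem[BH86]{BH86} J. Barnes and P. Hut. A hierarchical $O(N\log N)$ force-calculation algorithm. \emph{Nature}, 324, 1986.

\bibitem[BKM22]{BKM22} V. Braverman, A. Krishnan, and C. Musco. Sublinear time spectral density estimation. In \emph{STOC}, 2022.

\bibitem[BL04]{BL04} J. K. Bennighof and R. B. Lehoucq. An automated multilevel substructuring method for eigenspace computation in linear elastodynamics. \emph{SIAM J. Sci. Comput.}, 25, 2004.

\bibitem[BS05]{BS05} C. Bekas and Y. Saad. Computation of smallest eigenvalues using spectral Schur complements. \emph{SIAM J. Sci. Comput.}, 27, 2005.

\bibitem[Cup81]{Cup81} J. J. M. Cuppen. A divide and conquer method for the symmetric tridiagonal eigenproblem. \emph{Numer. Math.}, 36, 1981.

\bibitem[DZ23]{DZ23} M. Ding and P. Zhang. Efficient $1$-Laplacian solvers for well-shaped simplicial complexes: Beyond Betti numbers and collapsing sequences. In \emph{ESA}, 2023. arXiv:2302.06499.

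\bibitem[FHT20]{FHT20} M. F\"urer, C. Hoppen, and V. Trevisan. Efficient diagonalization of symmetric matrices associated with graphs of small treewidth. In \emph{ICALP}, 2020.

\bibitem[Fre03]{Fre03} R. W. Freund. Model reduction methods based on Krylov subspaces. \emph{Acta Numerica}, 12, 2003.

\bibitem[F\"ur14]{Fur14} M. F\"urer. Efficient computation of the characteristic polynomial of a tree and related tasks. \emph{Algorithmica}, 68, 2014.

\bibitem[GE95]{GE95} M. Gu and S. C. Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. \emph{SIAM J. Matrix Anal. Appl.}, 16, 1995.

\bibitem[GR87]{GR87} L. Greengard and V. Rokhlin. A fast algorithm for particle simulations. \emph{J. Comput. Phys.}, 73, 1987.

\bibitem[Har11]{Har11} S. Har-Peled. A simple proof of the existence of a planar separator. arXiv:1105.0103, 2011.

\bibitem[HM05]{HM05} S. Har-Peled and S. Mazumdar. Fast algorithms for computing the smallest $k$-enclosing circle. \emph{Algorithmica}, 41, 2005.

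\bibitem[KPSZ18]{KPSZ18} R. Kyng, R. Peng, R. Schwieterman, and P. Zhang. Incomplete nested dissection. In \emph{STOC}, 2018.

\bibitem[LGT18]{LGT18} L. Le Magoarou, R. Gribonval, and N. Tremblay. Approximate fast graph Fourier transforms via multilayer sparse approximations. \emph{IEEE Trans. Signal Inf. Process. Netw.}, 4, 2018.

\bibitem[LNZ17]{LNZ17} G. Labahn, V. Neiger, and W. Zhou. Fast, deterministic computation of the Hermite normal form and determinant of a polynomial matrix. \emph{J. Complexity}, 42, 2017.

\bibitem[LRT79]{LRT79} R. J. Lipton, D. J. Rose, and R. E. Tarjan. Generalized nested dissection. \emph{SIAM J. Numer. Anal.}, 16, 1979.

\bibitem[LT79]{LT79} R. J. Lipton and R. E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36, 1979.

\bibitem[MT90]{MT90} G. L. Miller and W. Thurston. Separators in two and three dimensions. In \emph{STOC}, 1990.

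\bibitem[MTTV98]{MTTV98} G. L. Miller, S.-H. Teng, W. Thurston, and S. A. Vavasis. Geometric separators for finite-element meshes. \emph{SIAM J. Sci. Comput.}, 19, 1998.

\bibitem[NP21]{NP21} V. Neiger and C. Pernet. Deterministic computation of the characteristic polynomial in the time of matrix multiplication. \emph{J. Complexity}, 67, 2021.

\bibitem[Ope26]{Ope26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem[OX22]{OX22} X. Ou and J. Xia. SuperDC: Superfast divide-and-conquer eigenvalue decomposition with improved stability for rank-structured matrices. \emph{SIAM J. Sci. Comput.}, 44, 2022.

\bibitem[Rei01]{Rei01} J. H. Reif. Efficient parallel computation of the characteristic polynomial of a sparse, separable matrix. \emph{Algorithmica}, 29, 2001.

\bibitem[Sha25]{Sha25} R. Shah. Fast Hermitian diagonalization with nearly optimal precision. arXiv:2408.09880.

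\bibitem[Sob25]{Sob25} A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. In \emph{ICALP}, 2025.

\bibitem[SW98]{SW98} W. D. Smith and N. C. Wormald. Geometric separator theorems and applications. In \emph{FOCS}, 1998.

\bibitem[VXCB16]{VXCB16} J. Vogel, J. Xia, S. Cauley, and V. Balakrishnan. Superfast divide-and-conquer method and perturbation analysis for structured eigenvalue solutions. \emph{SIAM J. Sci. Comput.}, 38, 2016.

\bibitem[Wie86]{Wie86} D. H. Wiedemann. Solving sparse linear equations over finite fields. \emph{IEEE Trans. Inform. Theory}, 32, 1986.

\bibitem[ZLS12]{ZLS12} W. Zhou, G. Labahn, and A. Storjohann. Computing minimal nullspace bases. In \emph{ISSAC}, 2012.

\end{thebibliography}

\appendix
\section{Missing Linear Algebra Proofs}\label{sect:appendix}

\begin{proof}[Proof of Fact~\ref{fact:polar}]
Every singular value $\sigma$ of $X$ is positive and satisfies $|\sigma-1|\le|\sigma^2-1|\le\alpha$. Replacing all singular values by $1$ gives the required isometry.
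\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:orth}]
Compute $K^*K$ exactly, and let $\mu=\eta^3/20$. By Theorem~\ref{thm:dense}, compute a $\mu$-diagonalization $(Q,\Lambda)$ of $K^*K$, with witness $\Omega$. Let $T$ be the set of indices $i$ with $\Lambda[i,i]\ge\eta^2/2$, and let $T'$ be its complement. Write $\Lambda_T=\Lambda[T,T]$, and let $\Omega_T$, $\Omega_{T'}$, and $Q_T$ denote the corresponding sets of columns.

The matrix $U_0=K\Omega_T\Lambda_T^{-1/2}$ satisfies $\norm{U_0^*U_0-\Id}\le2\mu/\eta^2=\eta/10$. By Fact~\ref{fact:polar}, some isometry $U$ with the same image is within $\eta/10$ of $U_0$. That image contains the columns of $K\Omega_T$. Therefore
\[
\norm{(\Id-UU^*)K}^2\le\norm{K\Omega_{T'}}^2\le\eta^2/2+\mu\le\eta^2.
\]
The matrix $KQ_T\Lambda_T^{-1/2}$ is within $3\sqrt2\,\mu/\eta\le\eta/4$ of $U_0$. We form $KQ_T$ exactly, scale its columns, and round to obtain a matrix $\widetilde U$ within $\eta/2$ of $KQ_T\Lambda_T^{-1/2}$. Then $\|\widetilde U-U\|\le\eta$. The two matrix products and the dense diagonalization take time $\Otil((m+s)s^{\omega-1})$.
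\end{proof}

\end{document}
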